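\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\D{\Delta}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\SL{{\rm SL}}

\title{On the middle partial quotients of $a/q$ and Zaremba's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it \small
We show that for every large prime $q$ there are $q^{1-o(1)}$ numerators $a$ for which no partial quotient of $a/q$ exceeds $(\log q)^{2/3}(\log\log q)^{1/3}$.
This gives a short proof of Shkredov's main theorem on Zaremba's conjecture in a restricted range only. We obtain neither bounded partial quotients nor composite denominators.
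We also show that the concluding step of Shkredov's argument is incorrect. Apart from results resting on that step, the best earlier bound known to us is $O(\log q/\log\log q)$.
}

\section{Introduction}

A fraction $a/q$ with $0<a<q$ and $(a,q)=1$ has exactly one expansion
\[
\frac aq=[0;c_1,\dots,c_s]=\cfrac{1}{c_1+\cfrac{1}{c_2+\cdots+\cfrac{1}{c_s}}}\,,\qquad c_s\ge 2\,.
\]
We write $M(a)$ for the largest of the partial quotients $c_1,\dots,c_s$.

Zaremba \cite{Z72} conjectured that $\min_a M(a)$ is bounded by a constant independent of $q$.
Bourgain and Kontorovich \cite{BK} confirmed this for a set of denominators of density one.
For an individual prime $q$ the classical estimate is Korobov's $\min_a M(a)\ll\log q$, see \cite{Korobov} and, for general $q$, \cite{ABH}.
The question comes from numerical integration: the points $(j/q,aj/q)$ of the torus have discrepancy $O(M(a)q^{-1}\log q)$, see \cite{Z66}.

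Moshchevitin, Murphy and Shkredov \cite{MMS2} went beyond Korobov's estimate by means of expansion in $\SL_2$.
Let $\mathcal Z$ consist of the integers with only large prime factors, the large square--free integers, and the prime powers with large exponent.

\begin{theorem}\label{t:MMS}
If $q\in\mathcal Z$, then $\min_a M(a)\ll\log q/\log\log q$.
\end{theorem}

Let $w_M$ be the Hausdorff dimension of the set of reals whose partial quotients are all at most $M$.
The main theorem of Shkredov's paper \cite[Theorem 8]{Sh} is the following statement.

\begin{claim}\label{c:Sh}
If $M$ exceeds a suitable absolute constant and $q\in\mathcal Z$, then $M(a)\le 100M$ for at least $q^{2w_M-1-o(1)}$ numerators $a$ coprime to $q$.
\end{claim}

Our aim was to give a simpler proof of Claim \ref{c:Sh} at full strength, and {\bf we have not achieved this}.
What we prove is the following.

\begin{theorem}\label{t:main}
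Let $q$ be a sufficiently large prime and
\begin{equation}\label{f:M}
M=(\log q)^{2/3}(\log\log q)^{1/3}\,.
\end{equation}
Then $M(a)\le M$ for at least $q^{1-17/M}$ integers $a$, $0<a<q$.
\end{theorem}

As $w_M\le1$, this yields Claim \ref{c:Sh} when $q$ is prime and $100M$ is at least the quantity \eqref{f:M}.
Theorem \ref{t:main} is also weaker than the bound $O(\sqrt{\log q})$ stated in \cite[Theorem 7]{Sh}.
However, both statements of \cite{Sh} are derived from its treatment of ``critical denominators'', and Zhang's extension to all $q$ \cite{Zhang} uses the same step.
In the Appendix we prove that the conclusion drawn from this step is false, and we indicate the lemma that fails.
This does not disprove Claim \ref{c:Sh}, which we expect to be true.
It does mean that, as far as we know, Theorem \ref{t:main} is the strongest bound proved for every large prime.

Let us describe the argument. Its beginning is taken from \cite{MMS2}, which builds on \cite{Mosh}.
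The first half of the expansion of $a/q$ is governed by the position of $a$, and the second half by the position of $a^{-1}$ modulo $q$.
Expansion in $\SL_2(\F_q)$ makes the halves independent, provided that we ignore the convergents with denominators near $\sqrt q$.
This produces a sparse set of $a$ with no large partial quotient away from the middle.
The difficulty is to show that these $a$ do not all have a large partial quotient in the middle.

To do so we look simultaneously at all dilates $\ell a$, where $\ell$ divides a fixed square--free number $d$.
The set of $\ell$ for which $\ell a$ is bad in the middle is determined by a single lattice, and has essentially only $d^{O(1)}$ possible values (Section \ref{sec:middle}).
On the other hand, the conditions away from the middle are nearly independent for different $\ell$ (Section \ref{sec:dilates}).
A high moment then shows that the dilates satisfying these conditions cannot concentrate on any one of so few sets.

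Several ingredients have well--known models.
Averaging over a symmetry and then taking a high moment is the scheme of Burgess \cite{Burgess}.
The contrast between few patterns and independent variables is a finite form of the disjointness of zero--entropy and Bernoulli systems \cite{Furstenberg}.
Lemma \ref{l:overlap} is an overlap estimate of the kind used in metric Diophantine approximation \cite{PV}, and the rounding to a grid in Proposition \ref{p:moments} is as in \cite{PS}.
We quote two deep results, Lemmas \ref{l:expansion} and \ref{l:Selberg}.
The first of them is the main external input of \cite{Sh} as well.

The symbols $\ll$, $\gg$, $\asymp$ and $O$ hide absolute constants, except in the Appendix, and $o(1)$ refers to $q\to\infty$.
We put $[n]=\{1,\dots,n\}$, write $\bar a$ for the inverse of $a$ modulo $q$, and write $\E_a$ for the average over $a\in\F_q^*$.
Both cardinality and Lebesgue measure are denoted by $|\cdot|$.

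\section{Preliminary results}

From now on $q$ is a large prime.
The first quoted result is \cite[Lemma 4]{MMS2}, see also \cite{MMS1}. It rests on the work of Helfgott \cite{Helfgott} and of Bourgain and Gamburd \cite{BG}.

\begin{lemma}\label{l:expansion}
There are absolute constants $c,\kappa\in(0,1)$ such that for all $A,B\subseteq\F_q$ and all positive integers $N\le q^c$ one has
\[
|\{(a,b,i)\in A\times B\times[N] : (a+2i)(b+2i)=1\}|
=\frac{N|A||B|}{q}+O\big(\sqrt{|A||B|}\,N^{1-\kappa}\big)\,.
\]
\end{lemma}

\begin{corollary}\label{c:expansion}
Let $1\le P\le q^c$, and let $F,G:\R/\Z\to[0,1]$ be step functions with at most $q/P$ discontinuities each. Then
\[
\E_a\,F(a/q)\,G(\bar a/q)=\int_0^1F\cdot\int_0^1G+O(P^{-\kappa/2})\,.
\]
\end{corollary}

\begin{proof}
Take $N=\lfloor\sqrt P\rfloor$, apply Lemma \ref{l:expansion} to the sets $\{a:F(a/q)>\xi\}$ and $\{b:G(b/q)>\xi'\}$, and integrate over $\xi,\xi'\in[0,1]$. This gives
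\[
\frac1{Nq}\sum_{i\in[N]}\sum_{a\ne0}F\Big(\frac{a-2i}q\Big)G\Big(\frac{\bar a-2i}q\Big)
=\frac1{q^2}\sum_{a,b}F\Big(\frac aq\Big)G\Big(\frac bq\Big)+O(N^{-\kappa})\,.
\]
For each $i$, removing the shifts changes only $O(Nq/P)$ terms.
The Riemann sums on the right differ from the integrals by $O(1/P)$.
\end{proof}

The second quoted result is a standard consequence of Selberg's spectral gap \cite{Selberg}. It is contained in the smoothed count recorded in \cite[Section 2.2]{BK2}.
Write $G_m=\SL_2(\Z/m\Z)$.

\begin{lemma}\label{l:Selberg}
Let $m\ge1$ and $Y\ge1$. Each element of $G_m$ is the reduction of $O(Y^2/|G_m|+Y^{3/2})$ matrices in $\SL_2(\Z)$ with entries bounded by $Y$.
\end{lemma}

\begin{corollary}\label{c:Selberg}
Let $X\ge Y\ge m^6$. Each element of $G_m$ is the reduction of $O(XY/|G_m|)$ matrices in $\SL_2(\Z)$ with top row bounded by $X$ and bottom row bounded by $Y$.
\end{corollary}

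\begin{proof}
Suppose the bottom row has sup--norm in $(Y'/2,Y']$.
Reducing the top row modulo the bottom one, we write the matrix as
$\left(\begin{smallmatrix}1&i\\0&1\end{smallmatrix}\right)\sigma$, where $|i|\ll X/Y'$ and $\sigma$ has entries $O(Y')$.
For each $i$ the class of $\sigma$ is prescribed, so there are $O(XY'/|G_m|+X\sqrt{Y'})$ such matrices.
Sum over $Y'=Y,Y/2,\dots$ and use $|G_m|\le m^3\le\sqrt Y$.
\end{proof}

We now fix the parameters. With $M$ as in \eqref{f:M}, put
\[
L=\log q\,,\qquad \eps=8/M\,,\qquad K=q^{\eps}\,,\qquad h=\lceil4\eps L\rceil\,,\qquad k=640h\,.
\]
Let $d$ be a product of $h$ distinct primes from $(L^3,2L^3]$, and let $\mathcal D$ be the set of its $2^h$ divisors.
Let $\D=4^u$ be the least power of $4$ with $\D\ge d^{18}$, and let $n_*$ be the least integer with $4^{n_*}\ge q$.
Then $h=L^{1/3+o(1)}$, $d\le L^{4h}$ and $u\asymp h\log L$.
The choice \eqref{f:M} means that $\eps^3L^2\log L=512$, and hence
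\begin{equation}\label{f:budget}
k\eps u\ll1\,,\qquad k\eps^2L\log L\ll1\,.
\end{equation}

For $j\ge0$ let $\mathcal F_j\subset\R$ be the set of reduced fractions $b/r$ with $2^j\le r<2^{j+1}$.
Its points are more than $4^{-j-1}$ apart.
Let $U_j\subset U_j^*\subset V_j$ be the open neighbourhoods of $\mathcal F_j$ of radii
\[
\eps4^{-j}/8\,,\qquad \eps4^{-j}\,,\qquad 4^{-j}/8\,.
\]
Each of these sets is $1$--periodic and consists of disjoint intervals centred at the points of $\mathcal F_j$.
The next lemma is a form of Korobov's criterion \cite{Korobov}.

\begin{lemma}\label{l:criterion}
If neither $a/q$ nor $\bar a/q$ lies in $\bigcup_{j<n_*}U_j$, then $M(a)\le M$.
\end{lemma}

\begin{proof}
Suppose that $c_{i+1}>M$. Let $p_i/q_i$ be the $i$th convergent, and put $x=q_i$, $y=aq_i-qp_i$.
Then $ax\equiv y\pmod q$ and $0<x|y|\le qq_i/q_{i+1}<q/M$.
Hence $a/q$ is at distance less than $1/(Mx^2)$ from a fraction with denominator $x$.
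Likewise $\bar a/q$ is at distance less than $1/(My^2)$ from a fraction with denominator $|y|$.
One of $x,|y|$ is below $\sqrt q$, and reducing the corresponding fraction only decreases its denominator.
Since $U_j$ has radius $4^{-j}/M$, this contradicts the assumption.
\end{proof}

\section{On dilates of a Cantor--type weight}\label{sec:dilates}

In place of the indicator of the complement of $\bigcup_{j<n}U_j$ we use the weight
\[
f_n=\prod_{0\le j<n}(1+\varphi_j)\,,\qquad\text{where}\qquad
\varphi_j=\frac{\eps1_{V_j}-1_{U_j}}{1-\eps}\,.
\]
The function $\varphi_j$ has integral zero over each interval of $V_j$, and $1+\varphi_j$ vanishes on $U_j$.
For $n\le n_*$ we have $0\le f_n\le(1-\eps)^{-n}\le K$, and $f_n$ has at most $4^{n+1}$ discontinuities per period.

\subsection{Overlaps of two dilates}

An {\it index} is a pair $\nu=(\ell,j)$ with $\ell\in\mathcal D$ and $j\ge0$. Put
\[
\rho_\nu=(\ell4^j)^{-1}\,,\qquad U^*_\nu=\{x:\ell x\in U_j^*\}\,.
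\]
The intervals of $U^*_\nu$ have length $2\eps\rho_\nu$ and their centres are $\rho_\nu/4$--separated.
So for any interval $I$ with $|I|\ge\rho_\nu$,
\begin{equation}\label{f:density}
\text{the intervals of $U^*_\nu$ that meet $I$ have total length $O(\eps|I|)$.}
\end{equation}

\begin{lemma}\label{l:overlap}
Let $\nu=(\ell,j)$ and $\mu=(\ell',j')$ be distinct indices with $j>u$.
Let $I$ be an interval such that $\D\rho_\nu\le|I|\le4\D\rho_\nu$ and $\rho_\nu/4\le\rho_\mu\le|I|$.
Suppose that some $y\in\ell I$ satisfies
\begin{equation}\label{f:dioph}
r|ry-b|\ge\eps/16\qquad\text{for all integers $b,r$ with }1\le r\le2^{j+1}\D^{-2/3}\,.
\end{equation}
Then $|I\cap U^*_\nu\cap U^*_\mu|\ll\eps^2|I|$.
\end{lemma}

\begin{proof}
Put $\theta=\rho_\nu/\rho_\mu\le4$.
If $\theta\le\eps$, then the intervals of $U_\mu^*$ are longer than $\rho_\nu$, and two applications of \eqref{f:density} give the result.

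Let $\theta>\eps$.
Call $b/r\in\mathcal F_j$ {\it marked} if the interval of $U_\nu^*$ centred at $b/(r\ell)$ meets $I\cap U_\mu^*$.
It suffices to show that there are $O(\eps\D)$ marked fractions.
We first turn this property into a congruence.

Write $R=2^j$, $R'=2^{j'}$, and $\ell'/\ell=m_1/m_2$ in lowest terms.
Then $m=m_1m_2$ divides $d$, and
\[
m_1R'/R=\sqrt{\theta m}\,,\qquad m_2R/R'=\sqrt{m/\theta}\,.
\]
For a marked $b/r$ there is $b'/r'\in\mathcal F_{j'}$ with $|b/(r\ell)-b'/(r'\ell')|\le5\eps\rho_\mu$.
Choose $\gamma=\left(\begin{smallmatrix}b&b^*\\r&r^*\end{smallmatrix}\right)\in\SL_2(\Z)$ with $0\le r^*<r$, and define a nonzero integer vector $(\alpha,\beta)$ by
\[
m_2b'=\alpha b+\beta b^*\,,\qquad m_1r'=\alpha r+\beta r^*\,.
\]
Then $\beta=m_1br'-m_2b'r$. Using $\theta>\eps$ in the second estimate, we get
\begin{equation}\label{f:box}
|\beta|\le20\eps\sqrt{m/\theta}\,,\qquad |\alpha|\le m_1r'/r+|\beta|\le22\sqrt{\theta m}\,.
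\end{equation}
Moreover,
\begin{equation}\label{f:cong}
\alpha b+\beta b^*\equiv0\pmod{m_2}\,,\qquad \alpha r+\beta r^*\equiv0\pmod{m_1}\,.
\end{equation}
If $m=1$, then $\ell=\ell'$ and $|\beta|\le20\sqrt\eps<1$. So $b/r=b'/r'$ and $\mu=\nu$, which is excluded.
Thus we may assume that $m>1$.

Next we count the matrices $\gamma$ in a residue class.
We have $|b/r-y|\le5\D/R^2$ and $b^*-r^*y=(r^*/r)(b-ry)-1/r$.
So both columns of $\gamma$ lie in the parallelogram
\[
\mathcal P=\{(z_1,z_2):|z_2|\le2R,\ |z_1-z_2y|\le11\D/R\}
\]
of area $88\D$.
The set $\D^{-2/3}\mathcal P$ contains no nonzero integer point.
For $z_2=0$ this follows from $R>\sqrt\D$, and for $z_2\ne0$ it follows from \eqref{f:dioph} and $22\D^{-1/3}<\eps/16$.
Hence the successive minima of $\mathcal P$ satisfy $\lambda_1\ge\D^{-2/3}$ and, by Minkowski's theorem, $\lambda_1\lambda_2\ll1/\D$.

Let the columns of $\gamma_0\in\SL_2(\Z)$ attain these minima.
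Two points of $\mathcal P$ have determinant at most $44\D$ in absolute value.
By Cramer's rule the top row of $\gamma_0^{-1}\gamma$ is bounded by $X=44\lambda_2\D$ and its bottom row by $Y=44\lambda_1\D$.
Here $XY\ll\D$ and $Y\ge\D^{1/3}\ge m^6$.
By Corollary \ref{c:Selberg}, each class in $G_m$ contains $O(\D/|G_m|)$ of our matrices $\gamma$.

Finally, fix $(\alpha,\beta)$ and let $g=\gcd(\alpha,\beta,m)$.
The proportion of classes in $G_m$ satisfying \eqref{f:cong} is $\prod_{p\mid m/g}(p+1)^{-1}\le g/m$.
The box \eqref{f:box} contains $O(\eps m/g^2+\sqrt m/g)$ nonzero vectors divisible by $g$.
Therefore the number of marked fractions is
\[
\ll\D\sum_{g\mid m}\Big(\frac\eps g+\frac1{\sqrt m}\Big)
=\eps\D\prod_{p\mid m}\Big(1+\frac1p\Big)+\D\prod_{p\mid m}\frac2{\sqrt p}\ll\eps\D\,,
\]
because $m$ has between $1$ and $h$ prime factors, all exceeding $L^3$.
\end{proof}

\subsection{Products of many dilates}

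\begin{proposition}\label{p:moments}
Let $n\le n_*$. Then $\int_0^1f_n=1+o(1)$, and for every $J\subseteq\mathcal D$ with $|J|\le k$ one has
\[
\int_0^1\prod_{\ell\in J}f_n(\ell x)\,dx\le e^{O(k)}\,.
\]
\end{proposition}

\begin{proof}
We insert the factors $1+\varphi_j(\ell x)$ one at a time, from coarse scales to fine ones.
Give the index $\nu=(\ell,j)$, where $\ell\in J$ and $j<n$, the {\it level} $s(\nu)=j+\lfloor\log_4\ell\rfloor$.
Then $4^{-s(\nu)-1}<\rho_\nu\le4^{-s(\nu)}$, and each level contains at most $|J|$ indices.
A {\it cell of order} $s\ge0$ is an interval $[i4^{-s},(i+1)4^{-s})\subseteq[0,1)$. The only cell of negative order is $[0,1)$.
Let $\tau$ be the least integer with $4^{-\tau}\le\eps^2$. Then $\tau\ll\log L$ and $3\tau<u$.

Let $\phi_\nu$ be obtained from $\varphi_j(\ell x)$ by taking the supremum over each cell of order $s(\nu)+\tau$.
Everything below holds equally if we take infima throughout, and our integral lies between the two resulting integrals.
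These cells have length at most $4\eps^2\rho_\nu$, so the following holds.
\begin{enumerate}
\item[(i)] $-1\le\phi_\nu\le2\eps$ and $|\phi_\nu|\le2\eps+1_{U_\nu^*}$.
\item[(ii)] $\phi_\nu(x)=-1$ if $\ell x$ is within $\eps4^{-j}/16$ of $\mathcal F_j$.
\item[(iii)] $|\int_I\phi_\nu|\ll\eps^2|I|$ for every cell $I$ of order $s(\nu)-\tau$.
\end{enumerate}
For (iii), note that rounding changes the function on $O(|I|/\rho_\nu)$ cells.
Before rounding, the integral vanishes if $I=[0,1)$. Otherwise only the two ends of $I$ contribute, and they give $O(\rho_\nu)=O(\eps^2|I|)$.

Order the indices so that the level does not decrease. Put
\[
W_\nu=\prod_{\mu<\nu}(1+\phi_\mu)\,,\qquad
W^{(t)}=\prod_{s(\mu)\le t}(1+\phi_\mu)\,,\qquad
A_\nu=\max_{\mu\le\nu}\int_0^1W_\mu\,.
\]
The function $W^{(t)}$ is constant on cells of order $t+\tau$.
Fix $\nu=(\ell,j)$, and write $s=s(\nu)$ and $W=W^{(s-u-\tau)}$.
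Thus $W$ is constant on cells of order $s-u$, and $\int W\le A_\nu$.
By (i) and \eqref{f:budget},
\begin{equation}\label{f:dom}
W_\mu\le(1+2\eps)^{k(u+\tau)}W\ll W\qquad\text{whenever }s-2\tau<s(\mu)\le s\,.
\end{equation}
Inserting the factor $1+\phi_\nu$ changes the integral by $\int W_\nu\phi_\nu$.
If $j\le u$, then this change is $O(\eps A_\nu)$ by \eqref{f:dom}, (i) and \eqref{f:density}.

If $j>u$, we use the identity
\[
W_\nu=W^{(s-2\tau)}+\sum_{\mu<\nu,\ s(\mu)>s-2\tau}W_\mu\phi_\mu\,.
\]
By (iii) the first term contributes $O(\eps^2A_\nu)$.
Let $I$ be a cell of order $s-u$ on which $W>0$.
The product $W$ includes all indices $(\ell,j')$ with $j'\le j-u-\tau$.
So by (ii) every $y\in\ell I$ satisfies $r|ry-b|\ge\eps/16$ for $1\le r<2^{j+1-u-\tau}$.
This implies \eqref{f:dioph}, because $3\tau<u$.
Now (i), \eqref{f:density} and Lemma \ref{l:overlap} give $\int_I|\phi_\mu\phi_\nu|\ll\eps^2|I|$ for each of the at most $2\tau|J|$ indices $\mu$ in the sum.
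In view of \eqref{f:dom}, the change is $O(\tau|J|\eps^2A_\nu)$.

We have shown that $|\int W_\nu\phi_\nu|\le\delta_\nu A_\nu$, where
\[
\Theta:=\sum_\nu\delta_\nu\ll|J|u\eps+|J|^2L\tau\eps^2\ll|J|^2\eps^2L\log L\,.
\]
By induction, every partial product, including the full one, has integral at most $e^\Theta$.
Consequently the integral of the full product differs from $1$ by at most $\Theta e^\Theta$.
It remains to note that $\Theta\ll k$ by \eqref{f:budget}, and that $\Theta=o(1)$ when $J=\{1\}$.
\end{proof}

\section{On large partial quotients near $\sqrt q$}\label{sec:middle}

Put $T=\lceil10\eps L/\kappa\rceil$, so that $2^{\kappa T/2}\ge K^3$. We use two cut--offs,
\[
n_0=n_*-T\,,\qquad n_1=n_*-kT\,,
\]
and the weights $\omega_n(a)=f_n(a/q)f_n(\bar a/q)\le K^2$ on $\F_q^*$.
Since $T\asymp h$ and $kT\asymp h^2$, we have
\begin{equation}\label{f:T}
2^T\le d\,,\qquad 16kd\le2^{kT}\le q^c\,,\qquad \eps kT=o(1)\,.
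\end{equation}

Let $B$ be the set of $a\in\F_q^*$ for which there are integers $j,r,y$ with
\[
n_0\le j<n_*\,,\qquad 0<r<2^{j+1}\,,\qquad |y|\le\eps q2^{-j}\,,\qquad ar\equiv y\pmod q\,.
\]
If $a/q\in U_j$ for some $n_0\le j<n_*$, then $a\in B$.
The pair $(r,y)$ determines $a$, and $y\ne0$. Hence
\begin{equation}\label{f:B}
|B|\le4\eps Tq\ll qL^{-1/3}\,.
\end{equation}
Our goal is to show that $B$ remains small after weighting by $\omega_{n_1}$.

\subsection{Few patterns in the middle}

\begin{lemma}\label{l:patterns}
There are a family $\mathcal G$ of at most $d^{15}$ subsets of $\mathcal D$ and a map $\G:\F_q^*\to\mathcal G$ such that
\[
\{\ell\in\mathcal D:\ell a\in B\}\subseteq\G(a)\quad\text{for all }a\,,
\qquad\text{and}\qquad \E_a\,2^{-h}|\G(a)|\ll L^{-1/3}\,.
\]
\end{lemma}

\begin{proof}
Consider the lattice $\Lambda_a=\{(x,y)\in\Z^2:y\equiv ax\pmod q\}$ of determinant $q$.
For $O(q/L^2)$ values of $a$ it has a nonzero vector of sup--norm below $\sqrt q/L$. For these $a$ put $\G(a)=\mathcal D$.
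For the other $a$ put $\G(a)=\{\ell\in\mathcal D:\ell a\in B\}$.
The bound on the average follows from \eqref{f:B}.

In the second case Minkowski's theorem gives a basis $(x_1,y_1)$, $(x_2,y_2)$ of $\Lambda_a$ with entries bounded by $L\sqrt q$.
We have $\ell a\in B$ exactly when, for some $n_0\le j<n_*$, the lattice has a point with
\[
\ell\mid x\,,\qquad 0<x<\ell2^{j+1}\,,\qquad |y|\le\eps q2^{-j}\,.
\]
By \eqref{f:T} such a point has sup--norm at most $2d\sqrt q$. So its coordinates $i_1,i_2$ in our basis are bounded by $4dL$.
Hence $\G(a)$ is determined by the residues of $x_1,x_2$ modulo $d$ and by the signs of the numbers
\[
i_1x_1+i_2x_2\,,\qquad i_1x_1+i_2x_2-\ell2^{j+1}\,,\qquad i_1y_1+i_2y_2\pm\eps q2^{-j}
\]
for all such $i_1,i_2,\ell,j$.
These signs record the position of each of the points $(x_1,x_2)$ and $(y_1,y_2)$ relative to a fixed set of at most $d^3$ lines.
There are $O(d^6)$ positions for each point, so $\G(a)$ takes $O(d^{14})$ values.
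\end{proof}

\subsection{The weight of the bad numerators}

\begin{lemma}\label{l:joint}
If $J\subseteq\mathcal D$ and $|J|\le k$, then $\E_a\prod_{\ell\in J}\omega_{n_1}(\ell a)\le d\,e^{O(k)}$.
\end{lemma}

\begin{proof}
Define the $1$--periodic functions
\[
F(x)=\prod_{\ell\in J}f_{n_1}(\ell x)\,,\qquad
G(x)=\prod_{\ell\in J}f_{n_1}\Big(\frac d\ell\,x\Big)\,,\qquad
G^*(x)=\sum_{i=0}^{d-1}G\Big(\frac{x+i}d\Big)\,.
\]
Since $\overline{\ell a}\equiv(d/\ell)\,\overline{da}$ and $d\cdot\overline{da}\equiv\bar a\pmod q$, we have
\[
\prod_{\ell\in J}\omega_{n_1}(\ell a)=F(a/q)\,G(\overline{da}/q)\le F(a/q)\,G^*(\bar a/q)\,.
\]
Here $F\le K^k$ and $G^*\le dK^k$.
By \eqref{f:T}, each of $F$ and $G^*$ has at most $kd4^{n_1+1}\le q2^{-kT}$ discontinuities per period.
Corollary \ref{c:expansion} with $P=2^{kT}$ bounds the average by
\[
d\int_0^1F\cdot\int_0^1G+O(dK^{2k}K^{-3k})\,.
\]
Now apply Proposition \ref{p:moments} to $J$ and to $\{d/\ell:\ell\in J\}$.
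\end{proof}

\begin{proposition}\label{p:middle}
One has $\E_a\,\omega_{n_1}(a)1_B(a)\ll L^{-1/15}$.
\end{proposition}

\begin{proof}
Write $\omega=\omega_{n_1}$. For a fixed $\G\subseteq\mathcal D$ we claim that
\begin{equation}\label{f:moment}
\E_a\Big(\sum_{\ell\in\G}\omega(\ell a)\Big)^k\le d\,e^{O(k)}\big(|\G|+kK^2\big)^k\,.
\end{equation}
Indeed, expand the power as a sum over $(\ell_1,\dots,\ell_k)$.
An entry $\ell_i$ is either new, with at most $|\G|$ choices, or equal to an earlier one, with at most $k$ choices.
Bound the factor of each repeated entry by $K^2$, and apply Lemma \ref{l:joint} to the remaining factors.

Our choice of $h$ gives $kK^2\le2^h/L$. Put
\[
Z(a)=\max_{\G\in\mathcal G}\ \frac1{|\G|+2^h/L}\sum_{\ell\in\G}\omega(\ell a)\,.
\]
Summing \eqref{f:moment} over $\mathcal G$, we obtain $\E_aZ^k\le d^{16}e^{O(k)}$.
Hence
\[
(\E_aZ^2)^{1/2}\le(\E_aZ^k)^{1/k}\ll d^{16/k}\le L^{1/10}\,.
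\]
Multiplication by $\ell$ permutes $\F_q^*$. So Lemma \ref{l:patterns} and the Cauchy--Schwarz inequality give
\begin{align*}
\E_a\,\omega(a)1_B(a)&=\E_a\,2^{-h}\sum_{\ell\in\mathcal D}\omega(\ell a)1_B(\ell a)\\
&\le\E_a\,Z(a)\big(2^{-h}|\G(a)|+1/L\big)\ll L^{1/10}\cdot L^{-1/6}\,.\qedhere
\end{align*}
\end{proof}

\section{The proof of Theorem \ref{t:main}}

The function $f_{n_0}$ has at most $4^{n_0+1}\le q2^{-T}$ discontinuities per period.
By Corollary \ref{c:expansion} with $P=2^T$ and Proposition \ref{p:moments},
\[
\E_a\,\omega_{n_0}(a)=\Big(\int_0^1f_{n_0}\Big)^2+O(K^2K^{-3})=1+o(1)\,.
\]
By \eqref{f:T} we have $\omega_{n_0}\le(1-\eps)^{-2kT}\omega_{n_1}\le2\omega_{n_1}$.
So Proposition \ref{p:middle} shows that the elements $a\in B$ contribute $o(1)$ to this average.
Since $\omega_{n_0}(a)=\omega_{n_0}(\bar a)$, the same is true of the elements with $\bar a\in B$.
As $\omega_{n_0}\le K^2$, there remain at least
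\[
\frac q{2K^2}=\frac12\,q^{1-16/M}\ge q^{1-17/M}
\]
numerators $a$ with $\omega_{n_0}(a)>0$ and $a,\bar a\notin B$.
The first condition keeps $a/q$ and $\bar a/q$ out of $U_j$ for $j<n_0$, and the second does so for $n_0\le j<n_*$.
By Lemma \ref{l:criterion}, all these numerators satisfy $M(a)\le M$. \qed

\begin{remark}
The exponent $2/3$ comes from \eqref{f:budget} and from the condition $\eps kT=o(1)$.
Even without these restrictions, the union bound \eqref{f:B} is nontrivial only for $M\gg\sqrt{\log q}$.
So this argument cannot reach bounded $M$ without a further idea.
\end{remark}

\section{Appendix}

Here we explain why the treatment of the middle in \cite{Sh} could not serve as our starting point.
Nothing above depends on this section.

\begin{proposition}\label{p:obstruction}
Fix $\eta\in(0,c]$ and a positive integer $\tilde M$.
Let $A\subseteq[q-1]$ be a disjoint union of intervals of length at least $q^\eta$, with $|A|\ge q^{1-\kappa\eta/10}$.
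Then the proportion of $a\in A\cap A^{-1}$ with $M(a)\le\tilde M$ tends to zero as $q\to\infty$ through the primes.
\end{proposition}

\begin{proof}
Let $S=\{a/q:M(a)\le\tilde M\}$.
Recall that $|x-b/r|\ge1/((\tilde M+2)r^2)$ for $x\in S$ and $1\le r<q$.
Put $Q=12(\tilde M+2)^3$, and cut an interval of length $\lambda\in[1/q,1]$ into $Q$ equal parts.
We claim that one of the parts misses $S$.
This is clear if the middle third misses $S$.
Otherwise a point of $S$ in the middle third has a convergent $b/r$ with $6/\lambda\le r^2\le6(\tilde M+1)^2/\lambda$.
Then the $2\lambda/Q$--neighbourhood of $b/r$ lies in our interval and misses $S$.

Let $F$ be the indicator of $\bigcup_{a\in A}[a/q,(a+1)/q)$.
Cut each of its at most $q^{1-\eta}$ intervals into $Q$ parts and discard one that misses $S$.
Do this $i$ times in all, where $i$ is maximal with $2Q^i\le q^{\eta/2}$.
The indicator $F'$ of what remains agrees with $F$ on $S$ and has at most $q^{1-\eta/2}$ discontinuities.
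Also $\int F'=(1-1/Q)^i\int F=o(\int F)$.
Apply Corollary \ref{c:expansion} with $P=q^{\eta/2}$ to the pairs $(F,F)$ and $(F',F)$.
The errors are $O(q^{-\kappa\eta/4})$, while $(\int F)^2\ge q^{-\kappa\eta/5}$. The result follows.
\end{proof}

For the rest of this section we use the notation of \cite{Sh}, where $N=q^{2\eps}$, $t=\sqrt{q/N}$ and $H=N^{9/20}$.
The set $A$ of \cite[Section 5.4]{Sh} consists of intervals of length $\gg N^{1/10}$ and has size $q^{1-O(1/M)}$.
The proof there concludes that a positive proportion of $A\cap A^{-1}$ has bounded partial quotients.
Fix a small $\eps>0$ and then a large $M$, as that proof permits.
Then this conclusion contradicts Proposition \ref{p:obstruction}.

The error can be traced to \cite[Lemma 32]{Sh}, as it is applied in \cite[Proposition 35]{Sh}.
The lemma is used to find denominators $x,y,z$ that satisfy no nontrivial linear relation with coefficients bounded by $C_1,C_2,C_3$.
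For fixed $\tilde M$ and $\delta$, the choices made there are
\[
C_1\asymp N^{1/4}\sqrt{z/x}\,,\qquad C_2\asymp N^{7/20}\sqrt{xz/q}\,,\qquad C_3\asymp N^{1/4}\sqrt{x/z}\,,
\]
with $tH\le y,z\le\sqrt q<x\le\sqrt q\,N^{2/7+1/1000}$.
The corresponding convergents $\hat x/x$, $\hat y/y$, $\hat z/z$ lie within $O(N^{1/10}/q)$ of one another.
But, as noted in \cite[Section 4.1]{Sh}, one always has
\[
(y\hat z-z\hat y)\,x+(z\hat x-x\hat z)\,y+(x\hat y-y\hat x)\,z=0\,.
\]
This relation is nontrivial because $x\ne y$.
Its coefficients are $O(N^{1/10}/q)$ times $yz$, $xz$ and $xy$, respectively.
Dividing them by $C_1,C_2,C_3$, we get in each case
\[
O\big(N^{-3/20}\sqrt{xz/q}\big)=O\big(N^{1/7+1/2000-3/20}\big)=o(1)\,.
\]
So the triple always satisfies a relation of the kind that the lemma is meant to exclude.

\end{document}
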